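# Leray self-similar blow-up for the Navier–Stokes equations with reweighted triads

Claude

*Autonomous unpublished manuscript*

**Abstract.** We multiply each triad interaction of the three-dimensional Navier–Stokes equations by a smooth factor $w\ge1$. The factor depends only on the shape of the triad and equals $1$ unless the triad is nearly equilateral. The resulting equation keeps the energy and helicity identities and the translation, rotation, Galilean and scaling symmetries. For a suitable $w$, we show that it has a nontrivial backward self-similar solution. We also show that it blows up, without forcing, from smooth compactly supported data for which the Navier–Stokes solution is global.

## 1. Introduction

### 1.1. Previous results

Write the Navier–Stokes equations on $\mathbb R^3$ as
$$\partial_tu-\Delta u=-\mathbb P\operatorname{div}(u\otimes u),\qquad \operatorname{div}u=0.\tag{NS}$$

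Building on Montgomery-Smith [MS], Gallagher and Paicu [GP] proved a separation theorem. They gave a model with the scaling of (NS) that preserves incompressibility and is globally well posed for small data in $BMO^{-1}$. It blows up for certain data, arbitrarily large in $\dot B^{-1}_{\infty,\infty}$, for which (NS) is global. Their model has no energy identity and no rotational or Galilean symmetry.

Tao [Ta, Theorem 1.5] obtained blow-up with the energy identity, and helicity conservation can also be arranged. His nonlinearity is an average of the Euler nonlinearity over rotations, dilations and multipliers. It is built from wavelets centred at the origin at a discrete sequence of scales, so it loses translation invariance and continuous scale invariance. The blow-up is of Type II. See [Co] for fractional dissipation.

Miller [Mi] proved blow-up for a Fourier-restricted equation with weak dissipation. For recent results on shell models, see [P, CDP].

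For (NS) itself, blow-up with a smooth force was obtained in [O, LR]. Lei and Ren [LR, §1.3] report that Alpöge and Buckmaster have announced unforced blow-up through a *discretely* self-similar profile. We have not seen that work and do not use it.

Two kinds of blow-up are known to be impossible for (NS):

- Smooth, rapidly decaying axisymmetric data without swirl give global smooth solutions [La, UY].
- There is no nonzero solution of Leray's form $(1-t)^{-1/2}U(x/\sqrt{1-t})$ with $U\in L^q$, $3\le q<\infty$ [NRS, Ts].

### 1.2. The new result

We write $u(x)=\int\hat u(\xi)e^{ix\cdot\xi}d\xi$, and $P_\xi$ is the projection onto $\xi^\perp$. A *weight* is a smooth, bounded, real, symmetric function $w$ on $(0,\infty)^3$ that is homogeneous of degree zero. Put
$$\widehat{Q_w(u,v)}(\xi)=-\frac i2P_\xi\int w(|\eta|,|\xi-\eta|,|\xi|)\big[(\xi\cdot\hat u(\eta))\hat v(\xi-\eta)+(\xi\cdot\hat v(\xi-\eta))\hat u(\eta)\big]d\eta,$$
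and consider mild solutions of
$$\partial_tu-\Delta u=Q_w(u,u),\qquad\operatorname{div}u=0.\tag{1}$$
For $w\equiv1$ this is (NS).

**Theorem.** *Let $0<\varepsilon<1/2$. There is a weight $w\geq1$, with $w(a,b,c)=1$ whenever $\max(a,b,c)\ge(1+\varepsilon)\min(a,b,c)$, for which the following hold.*

**(a)** *Equation (1) is invariant under translations, $O(3)$, Galilean transformations and all scalings $u\mapsto\lambda u(\lambda^2t,\lambda x)$. For divergence-free $u\in H^3$,*
$$\int Q_w(u,u)\cdot u=\int Q_w(u,u)\cdot\operatorname{curl}u=0.$$
*Small divergence-free data in $BMO^{-1}$ have a global solution, unique in a small ball of the space defined in §7.*

**(b)** *There is a smooth divergence-free field $U\ne0$, axisymmetric without swirl and in $L^q$ for all $3<q\le\infty$, such that $(1-t)^{-1/2}U(x/\sqrt{1-t})$ solves (1).*

**(c)** *There are divergence-free $u_0\in C_c^\infty(\mathbb R^3)$, axisymmetric without swirl and arbitrarily large in $\dot B^{-1}_{\infty,\infty}$, whose solution of (1) lies in $C([0,1);H^m)$ for all $m$ and satisfies*
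$$\sqrt{1-t}\;u(t,\sqrt{1-t}\,\cdot)\longrightarrow U\quad\text{uniformly as }t\uparrow1.$$
*In particular $u$ blows up in $L^\infty$ and in every $\dot B^s_{\infty,\infty}$ with $s>-1$. The solution of (NS) with the same data is global and smooth.*

This is the three-dimensional separation theorem of [GP] with energy, helicity and the missing symmetries restored. Every Navier–Stokes interaction is kept, with its sign, and only nearly equilateral ones are changed. Parts (b) and (c) are false for $w\equiv1$, so no blow-up theorem for (NS) contains them.

The theorem also contains [Ta, Theorem 1.5]. Fourier inversion in logarithmic variables gives
$$w-1=\int_{t_1+t_2+t_3=0}W(t)\,a^{it_1}b^{it_2}c^{it_3}\,dt$$
with $W$ a Schwartz function. Hence $Q_w$ is an averaged Euler operator in Tao's sense that uses only radial multipliers, with no rotations or dilations.

Our weight is large on some triads, and we claim no blow-up for (NS). The two-dimensional case of [GP] and its blow-up of *all* Besov norms have no counterpart here, because of the energy identity.

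### 1.3. Method

We concentrate $\hat U$ on $n$ spherical shells of relative width $h$. As $h\to0$, the profile equation has an exact Gaussian solution for a suitable choice of triads (§§3–4). The main work is to show that the linearization is surjective modulo variations of the weight and one direction reflecting conservation of energy. A contraction argument and the energy identity then give (b) in §5, and a stable manifold gives (c) in §6.

The idea of designing the equation around the blow-up comes from [MS, GP, Ta]. Triad-by-triad conservation is classical [Kr]. Viewing self-similar blow-up as a travelling wave in $\log|\xi|$ comes from shell models [DG]. Localizing a profile by finite-codimensional stability is a standard device; see for instance [MRRS].

## 2. The profile equation

The identity $-\mathbb P(u\cdot\nabla u)=\mathbb P(u\times\operatorname{curl}u)$ is an identity between symmetrized symbols. Since $w$ is symmetric, for divergence-free $u,v$ we get
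$$\int Q_w(u,u)\cdot v=(2\pi)^3\int_{\xi_1+\xi_2+\xi_3=0}w\,\det\big(\hat u(\xi_1),\widehat{\operatorname{curl}u}(\xi_2),\hat v(\xi_3)\big).\tag{2}$$
By symmetry, this vanishes for $v=u$ and for $v=\operatorname{curl}u$.

### 2.1. The angular interaction

Let $\Gamma=\{O\in O(3):Oe_3=\pm e_3\}$. A $\Gamma$-equivariant vector field is odd and axisymmetric without swirl. Let $\mathcal H$ be the Hilbert space of real, tangent, $\Gamma$-equivariant fields of class $W^{2,2}$ on $S^2$. We write $(\cdot,\cdot)$ for the $L^2(S^2)$ inner product.

For $\omega\in S^2$, $\mu=\omega\cdot e_3$ and even $\ell\ge2$, put
$$Z_\ell=\mu^{\ell-1}(e_3-\mu\omega),\qquad\mathcal H_\ell=\operatorname{span}(Z_2,Z_4,\dots,Z_\ell),$$
$$Y=Z_2,\qquad \tilde Y=Z_4-\tfrac37Z_2.$$
Then $(Y,\tilde Y)=0$. The union of the $\mathcal H_\ell$ consists of all polynomial fields in $\mathcal H$. It is dense, by polynomial approximation followed by tangential projection and averaging over $\Gamma$.

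Let $a,b,c$ be the sides of a nondegenerate triangle. For $\xi=c\omega$, let $\langle\cdot\rangle$ denote the average over the circle $\{\eta:|\eta|=a,\ |\xi-\eta|=b\}$, parametrized by an angle $\phi$. With $\omega_1=\eta/a$ and $\omega_2=(\xi-\eta)/b$, define
$$E_{a,b,c}(V,W)(\omega)=\big\langle P_\omega[(\xi\cdot V(\omega_1))W(\omega_2)+(\xi\cdot W(\omega_2))V(\omega_1)]\big\rangle.$$

**Lemma 1.** *The map $E_{a,b,c}:\mathcal H\times\mathcal H\to\mathcal H$ has norm $\lesssim c$ and is strongly continuous in $(a,b,c)$. The operator $E_{a,b,c}(Y,\cdot)$ is compact and is norm continuous in $(a,b,c)$.*

*Proof.* If $\omega$ and $\phi$ are uniformly distributed, so are $\omega_1$ and $\omega_2$. Hence $\|E(V,W)\|_{L^2}\le2c\|V\|_{L^p}\|W\|_{L^q}$ when $1/p+1/q=1/2$. Since $E$ commutes with $O(3)$, infinitesimal rotations act on it by the Leibniz rule. They generate the $W^{2,2}$ norm, and $W^{2,2}\subset L^\infty\cap W^{1,4}$. This gives the bound. Strong continuity follows by density of polynomial fields.

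Substitute $\omega_1=(c\omega-b\omega_2)/a$. Then $E(Y,\cdot)$ is a finite sum of operators $M_1S_\vartheta M_2$. Here the $M_i$ are multiplications by polynomial matrices depending continuously on $(a,b,c)$, and $S_\vartheta$ is the mean over $\omega\cdot\omega_2=\cos\vartheta$. On spherical harmonics of degree $m$, $S_\vartheta$ is multiplication by the Legendre polynomial $P_m(\cos\vartheta)$. This tends to zero as $m\to\infty$, locally uniformly in $\vartheta\in(0,\pi)$, which gives both remaining claims. ∎

Write $A=a^2$, $B=b^2$, $C=c^2$, and let $\sigma=4(\text{area})^2/(abc)^3$. This factor is positive and symmetric. Define
$$F_\ell(A,B,C)=2\big\langle\sin^2\!\phi\;pq^{\ell-1}[A+B+(A-B)(\ell p-2q)]\big\rangle,\tag{3}$$
where
$$q_0=\frac{B+C-A}{2C},\qquad q=q_0+\sqrt{q_0^2-B/C}\,\cos\phi,\qquad p=1-q.$$
Odd powers of the square root average to zero, so $F_\ell\in\mathbb Q[A,B,C^{-1}]$.

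**Lemma 2.** *We have*
$$E_{a,b,c}(Y,Z_\ell)\in\tfrac12\sigma C^{1+\ell/2}B^{1-\ell/2}F_\ell(A,B,C)\,Z_{\ell+2}+\mathcal H_\ell.$$
*Moreover $E_{a,b,c}(Y,Y)=\sigma(\kappa Y+\tau\tilde Y)$, where $\tau=\frac12C^2F_2$ and*
$$\begin{aligned}14\,\kappa(A,B,C)&=C^2(A+B)-C(A^2+B^2),\\32\,\tau(A,B,C)&=3C^2(A+B)+4C(A^2+B^2)+7(A+B)(A-B)^2-14(A-B)^4/C.\end{aligned}$$

*Proof.* By homogeneity take $c=1$. Choose an orthonormal frame $(\omega,e,e')$ with
$$\eta=x_1\omega+\rho e,\qquad\eta'=\xi-\eta=x_2\omega-\rho e,\qquad e_3=\mu\omega+te+t'e',$$
where $(t,t')=\sqrt{1-\mu^2}\,(\cos\phi,\sin\phi)$. Put
$$\Sigma=A+B,\qquad d=A-B=x_1-x_2,\qquad\theta=x_1x_2-\rho^2=(1-\Sigma)/2,$$
$$p=x_1\mu+\rho t,\quad q=x_2\mu-\rho t,\quad p_*=x_1t-\rho\mu,\quad q_*=x_2t+\rho\mu.$$
Then
$$Y(\omega_1)=\frac pa\Big[\frac{p_*}A(x_1e-\rho\omega)+t'e'\Big],\qquad Z_\ell(\omega_2)=\frac{q^{\ell-1}}{b^{\ell-1}}\Big[\frac{q_*}B(x_2e+\rho\omega)+t'e'\Big].$$
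By equivariance, $E(Y,Z_\ell)=f(\mu)(e_3-\mu\omega)$ for some $f$. Taking the scalar product with $e_3$ gives
$$(1-\mu^2)f=\frac{\rho}{a^3b^{\ell+1}}\big\langle pq^{\ell-1}[d\,t\,p_*q_*+t'^2(Aq_*-Bp_*)]\big\rangle.$$
We have $p_*q_*+pq=\theta(t^2+\mu^2)$ and $Aq_*-Bp_*=d\,\theta t+\rho\mu\Sigma$. So the square bracket equals $d\,t(\theta-pq)+\rho\mu\Sigma t'^2$. Integration by parts in $\phi$ gives $\langle t\psi(t)\rangle=\langle t'^2\psi'(t)\rangle$ for polynomials $\psi$. Therefore
$$f=\sigma B^{1-\ell/2}\Big\langle\sin^2\!\phi\,\big\{d\,(\partial_p-\partial_q)[pq^{\ell-1}(\theta-pq)]+\Sigma\mu\,pq^{\ell-1}\big\}\Big\rangle.\tag{4}$$
This is an odd polynomial in $\mu$ of degree at most $\ell+1$. The coefficient of $\mu^{\ell+1}$ is found by dropping $\theta$ and setting $\mu=1$, $t=i\cos\phi$. This gives the first claim.

Now let $\ell=2$. Since $\langle\sin^2\phi\rangle=\frac12$ and $\langle\sin^2\phi\cos^2\phi\rangle=\frac18$,
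$$2\tau=\Sigma(x_1x_2+\rho^2/4)+2d^2(x_1x_2+3\rho^2/4).$$
Here $4x_1x_2=1-d^2$ and $4\rho^2=2\Sigma-1-d^2$, so
$$32\tau=3\Sigma+2\Sigma^2+2d^2+7\Sigma d^2-14d^4.$$
Evaluating (4) at $\mu=1$, $t=0$ gives $\kappa+\frac47\tau=\frac18(\Sigma+\Sigma d^2-2d^4)$. Both formulas follow. ∎

### 2.2. Logarithmic radial variables

Let $X$ be the space of continuous $g:\mathbb R\to\mathcal H$ with
$$\|g\|_X=\sup_y(1+e^{2y})\|g(y)\|<\infty.$$
Define a real divergence-free field $u_g$ by $\hat u_g(e^y\omega)=\frac i{2\pi}e^{-2y}g(y)(\omega)$. Bipolar coordinates, $d\eta=\frac{ab}c\,da\,db\,d\phi$, give $Q_w(u_g,u_g)=\frac12u_{N_w(g,g)}$, where
$$N_w(g,\tilde g)(y)=e^y\iint w(e^{y'},e^{y''},e^y)\,E_{e^{y'},e^{y''},e^y}\big(g(y'),\tilde g(y'')\big)\,dy'dy''.$$
The integral is over nondegenerate triangles, and $N_w$ is symmetric.

The field $(1-t)^{-1/2}u_g(x/\sqrt{1-t})$ corresponds to $g(y+\frac12\log(1-t))$. So it solves $\partial_tu-\nu\Delta u=Q_w(u,u)$ whenever $g$ is locally absolutely continuous and
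$$L_\nu g:=-\partial_yg+2\nu e^{2y}g=N_w(g,g).\tag{5}$$

Put $[w]=\iint|w(e^{y'},e^{y''},1)|\,dy'dy''$, again over triangles. Note that $[1]=\frac1{2\pi}\int|\eta|^{-2}|e_3-\eta|^{-2}d\eta<\infty$. Lemma 1 and $\max(a,b)\ge c/2$ give
$$\|N_w(g,\tilde g)(y)\|\lesssim[w]\,\frac{e^{2y}}{1+e^{2y}}\,\|g\|_X\|\tilde g\|_X.\tag{6}$$
For $u=v=u_g$ the Fourier integrals behind (2) converge absolutely. Hence
$$\int e^{-y}\big(N_w(g,g),g\big)\,dy=0\qquad(g\in X).\tag{7}$$

## 3. Choice of the shells

Let $A_1,\dots,A_n$ be distinct positive numbers. In sums over $i,j,k$, these three indices are distinct.

An *array* $\beta$ assigns to each unordered triple $\{i,j,k\}$ three numbers $\beta_i^{ijk},\beta_j^{ijk},\beta_k^{ijk}$ with sum zero. Put
$$\kappa_k(\beta)=\sum_{i,j}\beta_k^{ijk}\kappa(A_i,A_j,A_k),\qquad\tau_k(\beta)=\sum_{i,j}\beta_k^{ijk}\tau(A_i,A_j,A_k).$$
For symmetric scalars $\gamma=(\gamma_{ijk})$, define $\kappa_k(\gamma)$ and $\tau_k(\gamma)$ in the same way, with $\gamma_{ijk}$ in place of $\beta^{ijk}_k$. Let $b_i=\prod_{m\ne i}(A_i-A_m)^{-1}$.

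**Lemma 3.**

1. *If $n\ge7$, the map $\beta\mapsto(\kappa_k,\tau_k)_k$ is onto $\mathbb R^{2n}$.*
2. *If $n\ge12$, the range of $\gamma\mapsto(\kappa_k,\tau_k)_k$ contains the hyperplane $\sum_k\kappa_k=0$.*
3. *If $n\ge12$, the kernel of the second map contains a $\gamma$ with $b_ib_jb_k\gamma_{ijk}>0$ for all triples.*

*Proof.* (1) For $B\ne C$, the four polynomials
$$\kappa(\cdot,B,C),\quad\kappa(\cdot,C,B),\quad\tau(\cdot,B,C),\quad\tau(\cdot,C,B)$$
are linearly independent. Indeed, up to nonzero factors they begin with
$$A^2-CA,\quad A^2-BA,\quad A^4-(4B+C/2)A^3,\quad A^4-(4C+B/2)A^3.$$
Their values at five distinct points therefore span $\mathbb R^4$. Fix $j\ne k$ and use five triples $\{i,j,k\}$ with $\beta_i^{ijk}=0$. We can then prescribe $\kappa_j,\tau_j,\kappa_k,\tau_k$, with all other outputs zero.

(2) Suppose $(\psi_k,\chi_k)_k$ annihilates the range. Then the symmetric function
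$$\Phi(i,j,k)=\sum_{\rm cyclic}\big[\psi_k\kappa(A_i,A_j,A_k)+\chi_k\tau(A_i,A_j,A_k)\big]$$
vanishes on distinct indices. For fixed $k$, each of its terms is a polynomial of degree at most $4$ in $A_i$ or in $A_j$.

Given $i\ne k$, choose six-element sets $I,J$ avoiding $k$, with $I\cap J=\{i\}$. Take the fifth divided difference over $I$ in the first index and over $J$ in the second. This annihilates $\Phi$, and the only term not known to vanish is a nonzero multiple of $\Phi(i,i,k)$. So $\Phi(i,i,k)=0$. The same argument with $k=i$ now gives $\Phi(i,i,i)=0$.

Since $\Phi(i,i,i)=\frac{21}{16}\chi_iA_i^3$, we get $\chi=0$. Then $\Phi(i,i,k)=\frac17(\psi_k-\psi_i)A_iA_k(A_k-A_i)$, so $\psi$ is constant.

(3) Take $\gamma_{ijk}=b_ib_jb_k(A_i-A_j)^2(A_j-A_k)^2(A_k-A_i)^2$, which vanishes on repeated indices. For fixed $j,k$, the sums over $i$ have the form $\sum_{i=1}^nb_iP(A_i)$ with $\deg P\le8\le n-2$. Such sums vanish. ∎

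The linearization will be governed by the following $n\times n$ matrices with zero diagonal:
$$M^+_\ell(\beta)_{kj}=\sum_i\beta_k^{ijk}F_\ell(A_i,A_j,A_k),\qquad M^-_\ell(\beta)_{kj}=\sum_i\beta_j^{ijk}F_\ell(A_i,A_j,A_k).$$

**Lemma 4.** *Let $14!$ divide $n$, and let the $A_j$ be algebraically independent over $\mathbb Q$. For every even $\ell\ge4$, neither $\det M_\ell^+$ nor $\det M_\ell^-$ vanishes identically on $\mathcal B=\{\beta:\tau_k(\beta)=0\text{ for all }k\}$.*

*Proof.* **Step 1: properties of $F=F_\ell$.** Let $I_m=2\langle\sin^2\phi\,q^m\rangle$, $\Sigma=A+B$ and $d=A-B$. By (3),
$$F=(\Sigma+\ell d)I_{\ell-1}-(\Sigma+(2\ell+2)d)I_\ell+(\ell+2)d\,I_{\ell+1}.$$
The numbers $\iota_m=2\langle\sin^2\phi\,(1+\cos\phi)^m\rangle$ are positive and nondecreasing in $m$. We have $I_m=\iota_mq_0^m$ if $B=0$, and $I_m\sim\iota_mq_0^m$ if $B/(Cq_0^2)\to0$. Put
$$\lambda_0=(\ell+1)2^{1-\ell}\iota_{\ell-1},\qquad\lambda_1=(2\ell+3)2^{-\ell}\iota_\ell,\qquad\lambda_2=(\ell+2)2^{-\ell-1}\iota_{\ell+1},$$
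so that $\lambda_1>\lambda_0>0$. For all even $\ell\geq2$ we obtain
$$F\sim-\lambda_2(A-B)^{\ell+2}C^{-\ell-1}\quad\text{as }C\to0\ (A\ne B),\text{ and as }B\to\infty,\tag{8}$$
$$C^{\ell+1}F(A,0,C)=A(C-A)^{\ell-1}\big[\lambda_0C^2-\lambda_1C(C-A)+\lambda_2(C-A)^2\big].\tag{9}$$

For $\ell\ge4$, $F$ is not symmetric in $A,B$. Indeed, if $p+q=1$ then
$$F(p^2,q^2,1)=pq^{\ell-1}[p^2+q^2+(p-q)(\ell p-2q)],$$
which has a simple zero at $p=0$ and a multiple zero at $q=0$.

**Step 2: adding one index.** Let $M$ be $M_\ell^+$ or the transpose of $M_\ell^-$. Thus
$$M_{kj}=\sum_i\beta_k^{ijk}\Theta(A_i,A_j,A_k),$$
with $\Theta(A,B,C)$ equal to $F(A,B,C)$ or $F(A,C,B)$ respectively. Let $\delta(n)$ be the least corank of $M$ on $\mathcal B$. It does not depend on the choice of algebraically independent numbers, and it is attained over the infinite field $\mathbb K=\mathbb Q(A_1,\dots,A_n)$.

We claim that $\delta(n+1)\le\delta(n)-1$ whenever $n\ge7$ and $\delta(n)>0$. It follows that $\delta(n_0)=0$ for some $7\le n_0\le14$. The lemma then follows by taking block-diagonal arrays with blocks of size $n_0$.

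To prove the claim, choose an optimal $\beta$ and nonzero $\psi,\chi\in\mathbb K^n$ with $M\psi=0$ and $\chi^TM=0$. Add an index $0$, with $A_0=S$ transcendental over $\mathbb K$. Consider arrays $\beta'$ supported on triples containing $0$ and satisfying $\tau_0(\beta')=0$. On this space define
$$\Lambda_1=\sum_jM(\beta')_{0j}\psi_j,\qquad\Lambda_2=\sum_k\chi_kM(\beta')_{k0}.$$
Step 3 shows that neither functional is identically zero. Choose $\beta'$ with $\Lambda_1\Lambda_2\ne0$. By Lemma 3(1), we can add old triples to $\beta'$ so that all $\tau_k(\beta')$ vanish. This does not change $\Lambda_1$ or $\Lambda_2$.

Take a maximal nonsingular submatrix of $M(\beta)$. Border the corresponding submatrix of $M(\beta+t\beta')$ using $\chi$, $\psi$ and the new coordinate. The resulting determinant is a nonzero multiple of $t^2\Lambda_1\Lambda_2$, plus $O(t^3)$. So the rank increases by at least two for small $t\neq0$, which proves the claim.

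**Step 3: the functionals are nonzero.** If $\Lambda_1\equiv0$, then
$$\frac{\psi_j\Theta(A_i,A_j,S)+\psi_i\Theta(A_j,A_i,S)}{F_2(A_i,A_j,S)}\quad\text{does not depend on the pair }i\ne j.\tag{10}$$
If $\Lambda_2\equiv0$, testing on the single triple $\{i,j,0\}$ with entries $(1,-1,0)$ gives
$$\chi_i\Theta(A_j,S,A_i)=\chi_j\Theta(A_i,S,A_j).\tag{11}$$
These would be identities of rational functions of $S$, so we may let $S$ vary. There are four cases.

*Condition (10) for $M^+$.* Let $S\to0$. By (8), $(\psi_i+\psi_j)(A_i-A_j)^{\ell-2}$ is constant. The constant is nonzero, since otherwise $\psi=0$. So $f_{ij}=(A_i-A_j)^{2-\ell}$ satisfies $f_{12}+f_{34}=f_{13}+f_{24}$. This is false when the indices are ordered so that $A_1<A_2<A_3<A_4$.

*Condition (10) for $M^-$.* As $S\to\infty$, $F_2(A_i,A_j,S)\to\frac3{16}(A_i+A_j)$. By (8), the ratio $(\psi_iA_i^{-\ell-1}+\psi_jA_j^{-\ell-1})/(A_i+A_j)$ is constant. After normalization this forces $\psi_i=A_i^{\ell+2}$. By (9), the numerator of (10) at $S=0$ is then
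$$(\lambda_0-\lambda_1)A_iA_j(A_i+A_j)(A_i-A_j)^\ell.$$
Letting $S\to0$ and using (8) for $F_2$, we find that $A_iA_j(A_i+A_j)(A_i-A_j)^{\ell-4}$ does not depend on the pair. This contradicts algebraic independence.

*Condition (11) for $M^+$.* Letting $S\to\infty$ shows that $\chi_iA_i^{-\ell-1}$ is a nonzero constant. Taking $S=0$, the polynomial (9) must be symmetric in $A,C$. But it is divisible by $A$ and not by $C$.

*Condition (11) for $M^-$.* Letting $S\to0$ shows that $\chi$ is constant. Then $F$ is symmetric in its first two arguments, contrary to Step 1. ∎

**Proposition 5.** *For every multiple $n$ of $14!$ there are algebraically independent $r_1,\dots,r_n\in(1,1+\varepsilon)$ and an array $\beta$ such that, with $A_j=r_j^2$,*
$$\tau_k(\beta)=0,\qquad\tfrac12\le r_k\kappa_k(\beta)\le2,\qquad|\beta_k^{ijk}|\le C_\varepsilon n^{-2},$$
*and $M_\ell^\pm(\beta)$ is invertible for every even $\ell\ge4$.*

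*Proof.* Fix seven disjoint compact intervals in $(1,1+\varepsilon)$. Choose $N=n/7$ radii in each, all algebraically independent. For every selection of one radius from each interval, Lemma 3(1) gives an array on these seven indices with $\tau_k=0$ and $\kappa_k=1/r_k$. By compactness, these arrays can be taken bounded in terms of $\varepsilon$ alone.

Add the $N^7$ arrays and divide by $N^6$. Each index lies in $N^6$ selections and each triple in at most $N^4$. The result has $\tau_k=0$, $r_k\kappa_k=1$, and entries $O(N^{-2})$. By Lemma 4, an arbitrarily small perturbation within $\mathcal B$ avoids the zero sets of the countably many determinants. ∎

Let $y_k=\log r_k$. Define $\alpha_k$ by $\alpha_k^2=r_k\kappa_k(\beta)$ and $\alpha_kb_k>0$, and put
$$\nu_0=\frac{\sum_k\alpha_k^2/r_k}{4\sum_k\alpha_k^2r_k}.$$
The $y_k$ are linearly independent over $\mathbb Q$. We write $\sigma_{ijk}$ and $E_{ijk}$ for $\sigma$ and $E$ at $(r_i,r_j,r_k)$.

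## 4. The thin-shell limit

### 4.1. An exact Gaussian solution

Let $G(z)=(2\pi)^{-1/4}e^{-z^2/4}$. The functions $G_m=G\,\mathrm{He}_m/\sqrt{m!}$, with $\mathrm{He}_m$ the monic Hermite polynomials, form an orthonormal basis of $L^2(\mathbb R)$. They satisfy
$$2G_m'=\sqrt m\,G_{m-1}-\sqrt{m+1}\,G_{m+1}.$$

For $z\in\mathbb R^3$ put
$$|z|_*^2=(z_1-z_2)^2+(z_2-z_3)^2+(z_3-z_1)^2,\qquad K(z)=c_*e^{-|z|_*^2/4}.$$
Choose $c_*$ so that $K(z)G(z_1)G(z_2)G(z_3)$ is a probability density. Its exponent is $-|z|^2+\frac14(z_1+z_2+z_3)^2$. It is therefore the law of a centred Gaussian vector $\zeta$ with variances $1$ and covariances $\frac12$.

If $t_1+t_2+t_3=0$, then $\operatorname{Cov}(t\cdot\zeta,\zeta_j)=t_j/2$. The conditional expectation of a Wick product is the Wick product of the conditional expectations [J, Chapter 4]. Hence
$$\mathbb E[\,{:}(t\cdot\zeta)^m{:}\mid\zeta_3]=(t_3/2)^m\,\mathrm{He}_m(\zeta_3),\tag{12}$$
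$$\mathbb E[(t\cdot\zeta)\mathrm{He}_m(\zeta_2)\mid\zeta_3]=2^{-m-1}t_3\,\mathrm{He}_{m+1}(\zeta_3)+2^{-m}m\,t_2\,\mathrm{He}_{m-1}(\zeta_3).\tag{13}$$

A *family* $p=(p_{ijk})$ consists of real polynomials in the differences of $z_1,z_2,z_3$, invariant under simultaneous permutations of indices and variables. Let $\mathcal P$ be the space of $n$-tuples of finite linear combinations of the $G_mY$ and $G_m\tilde Y$. Define $\mathcal Np\in\mathcal P$ by
$$(\mathcal Np)_k(z_3)=r_k\sum_{i,j}\alpha_i\alpha_j\iint(Kp_{ijk})(z)\,G(z_1)G(z_2)\,dz_1dz_2\;E_{ijk}(Y,Y).$$
With $\bar p_{ijk}=\sigma_{ijk}\alpha_i\alpha_j\alpha_k\,p_{ijk}$, this reads
$$(\mathcal Np)_k(z)=\frac{r_k}{\alpha_k}G(z)\sum_{i,j}\mathbb E[\bar p_{ijk}(\zeta)\mid\zeta_3=z]\;\big(\kappa(A_i,A_j,A_k)Y+\tau(A_i,A_j,A_k)\tilde Y\big).$$

With $\gamma$ from Lemma 3(3), define two families by
$$\bar p^{\,\beta}_{ijk}=\beta_i^{ijk}z_1+\beta_j^{ijk}z_2+\beta_k^{ijk}z_3,\qquad\bar p^{\,\gamma}_{ijk}=\gamma_{ijk}(1+|z|_*^2).$$
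Then
$$\mathcal Np^\beta=(-\alpha_kG'Y)_k,\qquad\mathcal Np^\gamma=0,\qquad p^\gamma_{ijk}\gtrsim1+|z|_*^2.\tag{14}$$
The first identity is the thin-shell limit of (5). The family $p^\gamma$ will make the weight positive.

For $f\in\mathcal P$ put
$$\mathcal E(f)=\sum_k\frac{\alpha_k}{r_k}\int(f_k(z),Y)\,G(z)\,dz.$$

**Lemma 6.** *The range of $\mathcal N$ contains $\ker\mathcal E$.*

*Proof.* Work in each Hermite degree $m$ separately. Degrees $0$ and $1$ are parts (2) and (1) of Lemma 3. For $m\ge2$, the polynomials $t_1^m,t_2^m,(t_1+t_2)^m$ are linearly independent. By (12), a single triple can therefore produce $\mathrm{He}_m$ at one of its indices and zero at the other two. For each $k$, the vectors $(\kappa,\tau)(A_i,A_j,A_k)$ span $\mathbb R^2$ by Lemma 3(1). ∎

### 4.2. The linearization

Since the weight is scale invariant, shell $m$ can take the place of shell $i$ in a dilated copy of the triangle $(r_i,r_j,r_k)$. The linearization therefore acts on the finite set of *sites*
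$$\mathcal S=\{y_k+y_m-y_i:\ i\ne k,\ 1\le m\le n\}.$$
Call the $y_k$ *main* sites and the others *secondary*. By linear independence, $y_k+y_m-y_i$ is main exactly when $m=i$. Put
$$\mathcal Z=L^2\big((1+z^2)dz;\mathcal H\big)^{\mathcal S},\qquad\mathcal X=L^2\big((1+z^2)^{-1}dz;\mathcal H\big)^{\mathcal S},$$
with the maximum norm over sites. We regard $\mathcal P$ as a subspace of $\mathcal Z$ supported on the main sites.

For a family $p$, define
$$(\mathcal A_pv)_s(z_3)=2e^s\sum_{\substack{i,j,k,m\\y_k+y_m-y_i=s}}\alpha_m\iint(Kp_{ijk})(z)\,G(z_1)\,E_{r_m,e^{s'},e^s}\big(Y,v_{s'}(z_2)\big)\,dz_1dz_2,$$
where $s'=y_j+y_m-y_i$. For some $c>0$,
$$|K(z)p_{ijk}(z)G(z_1)|\lesssim e^{-c|z|^2}.\tag{15}$$
Each term is thus the tensor product of a Hilbert–Schmidt operator and a compact operator on $\mathcal H$. So $\mathcal A_p:\mathcal X\to\mathcal Z$ is compact. It does not couple main and secondary sites.

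Define a bounded operator $\mathcal R:\mathcal Z\to\mathcal X$ by
$$(\mathcal Rf)_s(z)=\int_z^\infty f_s+\sum_{s'>s}e^{-\nu_0(e^{2s'}-e^{2s})}\int_{\mathbb R}f_{s'}.$$

**Proposition 7.** *For $n$ large there are a family $p^0$ and a finite-dimensional space $\mathcal V\subset\mathcal P$ such that $p^0_{ijk}\ge1$, $\mathcal Np^0=(-\alpha_kG'Y)_k$, and the map*
$$\mathcal Z\times\mathcal V\to\mathcal Z,\qquad(f,\varpi)\mapsto f-\mathcal A_{p^0}\mathcal Rf-\varpi\tag{16}$$
*is onto.*

*Proof.* Let $\mathcal A=\mathcal A_{p^\beta}$, and let
$$(\mathcal R_0f)_s(z)=\tfrac12\Big(\int_z^\infty f_s-\int_{-\infty}^zf_s\Big).$$
We first show that $I-\mathcal A\mathcal R_0$ is onto modulo $\mathcal P$.

**Step 1: secondary sites.** A secondary site $y_k+y_m-y_i$ determines $i$ and the unordered pair $\{k,m\}$. It therefore receives at most $2n$ terms. By Proposition 5 and Lemma 1, each has norm $O_\varepsilon(n^{-2})$. Fix $n$ so large that $\|\mathcal A\mathcal R_0\|<1$ on the secondary sites. Then $I-\mathcal A\mathcal R_0$ is invertible there.

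**Step 2: main sites.** For $V\in\mathcal H^n$, (13) gives
$$\mathcal A(G_mV)=2^{-m}\sqrt{m+1}\,G_{m+1}T^+V+2^{1-m}\sqrt m\,G_{m-1}T^-V,$$
where
$$(T^+V)_k=r_k\sum_{i,j}\frac{\beta_k^{ijk}E_{ijk}(Y,V_j)}{\sigma_{ijk}\alpha_j\alpha_k},\qquad(T^-V)_k=r_k\sum_{i,j}\frac{\beta_j^{ijk}E_{ijk}(Y,V_j)}{\sigma_{ijk}\alpha_j\alpha_k}.$$
By Lemma 2, the block of $T^\pm$ from $Z_\ell$ to $Z_{\ell+2}$ is $M_\ell^\pm(\beta)$, multiplied on both sides by invertible diagonal matrices. Hence $\mathcal H_\ell^n+T^\pm\mathcal H_\ell^n=\mathcal H_{\ell+2}^n$ for $\ell\ge4$. Induction on $\ell$ and density give the following fact.

$(*)$ *If $c\in(\mathcal H^n)^*$ vanishes on $\mathcal H_4^n$ and $c\circ(I+\lambda T^\pm)=0$ for some $\lambda\ne0$, then $c=0$.*

The range of $I-\mathcal A\mathcal R_0$ is closed and has finite codimension. It is therefore enough to show that a functional $\varphi$ annihilating this range and $\mathcal P$ is zero. Regard $\varphi$ as an $(\mathcal H^n)^*$-valued function in $L^2((1+z^2)^{-1}dz)$, and put $c_m=\int\varphi\,G_m$. Each $c_m$ vanishes on $\mathcal H_4^n$.

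Since $\mathcal R_0(-G_m'V)=G_mV$, testing on $f=-G_m'V$ gives
$$\sqrt{m+1}\;c_{m+1}\circ(I-2^{1-m}T^+)=\sqrt m\;c_{m-1}\circ(I+2^{2-m}T^-),\qquad m\ge0.\tag{17}$$
Taking $m=0,2,4,\dots$ and using $(*)$, we find that all odd coefficients vanish. So $\varphi$ is even.

We also have $\varphi=-\mathcal R_0\mathcal A^*\varphi$, and $\mathcal A^*\varphi$ has Gaussian decay by (15). Thus $\varphi$ converges at a Gaussian rate to opposite limits at $\pm\infty$. Since $\varphi$ is even, these limits are zero. Hence $\varphi\in L^2(dz)$ and $\sum\|c_m\|^2<\infty$.

Suppose some even coefficient is nonzero. By (17) and $(*)$, all later even coefficients are nonzero. For large odd $m$, (17) gives
$$\|c_{m+1}\|^2\ge\frac m{m+1}\big(1-O(2^{-m})\big)\|c_{m-1}\|^2.$$
So $\|c_m\|^2\gtrsim m^{-1/2}$ for large even $m$, which is not summable. Therefore $\varphi=0$.

**Step 3: from $\mathcal R_0$ to $\mathcal R$.** Both $\mathcal A$ and $\mathcal R_0$ reverse parity in $z$, and $\mathcal P$ is invariant under $z\mapsto-z$. The operator $\mathcal R_1=\mathcal R-\mathcal R_0$ kills odd functions and takes values constant in $z$.

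Given $F\in\mathcal Z$, first choose an even $f_e$ and then an odd $f_o$ such that, modulo $\mathcal P$,
$$(I-\mathcal A\mathcal R_0)f_e=F_{\rm even},\qquad(I-\mathcal A\mathcal R_0)f_o=F_{\rm odd}+\mathcal A\mathcal R_1f_e.$$
Then $(I-\mathcal A\mathcal R)(f_e+f_o)=F$ modulo $\mathcal P$. Since $I-\mathcal A\mathcal R$ is Fredholm, a finite-dimensional $\mathcal V\subset\mathcal P$ suffices. So (16) is onto with $p^\beta$ in place of $p^0$.

**Step 4: positivity.** Let $(S_1,S_2)$ be a bounded right inverse of that map, and put $p^0=p^\beta+\theta p^\gamma$. Composing (16) with $(S_1,S_2)$ gives $I-\theta\mathcal A_{p^\gamma}\mathcal RS_1$. By compactness, this is invertible for all $\theta$ outside a discrete set. By (14), any sufficiently large such $\theta$ works. ∎

## 5. Construction of the weight and the profile

All the objects above are now fixed. Constants may depend on them but not on the small parameter $h>0$.

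Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\chi_h(z)=\chi(|z|_*^2/\log^2h)$. For a family $p$, define the weight
$$w_h[p](e^{y'},e^{y''},e^y)=h^{-3}\sum_{i,j,k}(\chi_hKp_{ijk})\Big(\frac{y'-y_i}h,\frac{y''-y_j}h,\frac{y-y_k}h\Big).$$
For small $h$ it is supported where $\max(a,b,c)<(1+\varepsilon)\min(a,b,c)$, and $[w_h[p]]\lesssim h^{-1}$. Write $N^p=N_{w_h[p]}$. The approximate profile is
$$g_0(y)=\sum_k\alpha_kG\Big(\frac{y-y_k}h\Big)Y.$$

Let $\|f\|_1=\int(1+e^{2y})\|f(y)\|\,dy$. The operator
$$Rf(y)=\int_y^\infty e^{-\nu_0(e^{2y'}-e^{2y})}f(y')\,dy'$$
satisfies $L_{\nu_0}Rf=f$ and
$$\|Rf\|_X\le\|f\|_1,\qquad\|Rf\|_X\le(2\nu_0)^{-1}\sup_y\,e^{-2y}(1+e^{2y})\|f(y)\|.\tag{18}$$
To pass between the variables $y$ and $z$, set
$$(I_hv)_s(z)=v(s+hz),\qquad J_hf(y)=\sum_{s\in\mathcal S}h^{-1}f_s\Big(\frac{y-s}h\Big)\mathbf 1_{|y-s|\le1}.$$
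Uniformly in $h$, we have $\|I_hv\|_{\mathcal X}\lesssim\|v\|_X$ and $\|J_hf\|_1\lesssim\|f\|_{\mathcal Z}$.

**Lemma 8.** *For each family $p$, the following hold as $h\to0$.*

1. *$\|2N^p(g_0,v)-J_h\mathcal A_pI_hv\|_1\le o(1)\|v\|_X$.*
2. *There is $\mathcal N'p\in\mathcal P$ with $\|N^p(g_0,g_0)-J_h(\mathcal Np+h\mathcal N'p)\|_1=O(h^2)$.*
3. *$I_hRJ_h\to\mathcal R$ in operator norm from $\mathcal Z$ to $\mathcal X$.*

*Proof.* Consider the term $(i,j,k)$ of the weight and the $m$-th Gaussian of $g_0$. With $s,s'$ as in the definition of $\mathcal A_p$, substitute
$$y'=y_m+hz_1,\qquad y''=s'+hz_2,\qquad y=s+hz_3.$$
Since $\chi_hKp_{ijk}$ depends only on differences, the contribution to $N^p(g_0,v)(y)$ is
$$h^{-1}\alpha_me^y\iint(\chi_hKp_{ijk})(z)\,G(z_1)\,E_{e^{y'},e^{y''},e^y}\big(Y,v(s'+hz_2)\big)\,dz_1dz_2.$$
By (15), the region $|z|>\frac12|\log h|$ contributes less than any power of $h$. On its complement $\chi_h=1$, and by Lemma 1 the operator $e^yE(Y,\cdot)$ is within $o(1)$ of its value at $z=0$. This proves (1).

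Now take $v=g_0$. On the same complement, up to errors smaller than any power of $h$, the value $g_0(s'+hz_2)$ is zero if $m\ne i$ and is $\alpha_jG(z_2)Y$ if $m=i$. By Lemma 2, $e^yE(Y,Y)$ is a smooth $\mathcal H_4$-valued function of $(y',y'',y)$. Expand it to first order in $hz$. Conditional expectations of polynomials in $\zeta$ are polynomials, so (2) follows.

Finally, the scalar integral kernels of $I_hRJ_h$ are bounded by $1$ and converge almost everywhere to those of $\mathcal R$. Dominated convergence in the weighted Hilbert–Schmidt norm gives (3). ∎

### 5.1. A first-order correction

Put $f_*=(2r_k^2\alpha_kGY)_k\in\mathcal P$, so that $\mathcal E(f_*)>0$. For bounded $\nu$, Proposition 7 and Lemma 8(2) give, in the norm $\|\cdot\|_1$,
$$L_\nu g_0-N^{p^0}(g_0,g_0)=hJ_h(\nu f_*-\mathcal N'p^0)+O(h^2).\tag{19}$$
Integration by parts and the definition of $\nu_0$ give
$$\int e^{-y}(L_\nu g_0,g_0)\,dy=\int\big(2\nu e^y-\tfrac12e^{-y}\big)(g_0,g_0)\,dy=h(\nu-\nu_0)\mathcal E(f_*)+O(h^2).\tag{20}$$
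Also $\int e^{-y}(J_hf,g_0)\,dy\to\mathcal E(f)$ for $f\in\mathcal P$.

Pair (19) with $e^{-y}g_0$ at $\nu=\nu_0$ and use (7). This shows that $\mathcal E(\nu_0f_*-\mathcal N'p^0)=0$. By Lemma 6 there is a family $p^1$ with $\mathcal Np^1=\nu_0f_*-\mathcal N'p^0$. Hence
$$\|L_\nu g_0-N^{p^0+hp^1}(g_0,g_0)\|_1\lesssim h^{3/2}\qquad\text{for }|\nu-\nu_0|\le h^{1/2}.\tag{21}$$

### 5.2. Solving up to one scalar

By Lemma 6, there are linear maps $\varpi\mapsto p(\varpi)$ and $\varpi\mapsto\lambda(\varpi)$ on $\mathcal V$ such that $\varpi=\mathcal Np(\varpi)+\lambda(\varpi)f_*$. For $(v,\varpi)\in X\times\mathcal V$, put
$$g=g_0+v,\qquad w=h^2+w_h[p^0+hp^1+p(\varpi)].$$
For each $\nu$ with $|\nu-\nu_0|\le h^{1/2}$, we solve
$$L_\nu g=N_w(g,g)+\lambda(\varpi)J_hf_*.\tag{22}$$

Write $p=p(\varpi)$ and $\mathcal L_h(v,\varpi)=v-RJ_h(\mathcal A_{p^0}I_hv+\varpi)$. Equation (22) follows from $\mathcal L_h(v,\varpi)=\Psi_\nu(v,\varpi)$, where
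$$\begin{aligned}\Psi_\nu=R\Big\{&\big[N^{p^0+hp^1}(g_0,g_0)-L_\nu g_0\big]+\big[N^p(g_0,g_0)-J_h\mathcal Np\big]\\&+\big[2N^{p^0}(g_0,v)-J_h\mathcal A_{p^0}I_hv\big]+2N^{hp^1+p}(g_0,v)\\&+N^{p^0+hp^1+p}(v,v)+h^2N_1(g,g)-2(\nu-\nu_0)e^{2y}v\Big\}.\end{aligned}$$

The operator $\mathcal L_h$ has a right inverse bounded uniformly in $h$. Indeed, $v=F+RJ_hf$ solves $\mathcal L_h(v,\varpi)=F$ as soon as
$$f-\mathcal A_{p^0}I_hRJ_hf-\varpi=\mathcal A_{p^0}I_hF.$$
By Lemma 8(3), the operator on the left converges in norm to the surjection (16).

On the unit ball, (6), (18), (21) and Lemma 8 bound the seven terms of $\Psi_\nu$ in $X$ by constant multiples of
$$h^{3/2},\quad h|\varpi|,\quad o(1)\|v\|,\quad(h+|\varpi|)\|v\|,\quad h^{-1}\|v\|^2,\quad h^2,\quad h^{1/2}\|v\|.$$
These bounds are uniform in $\varpi$ because $\mathcal V$ is finite-dimensional. For any fixed $M$, the same multilinear estimates show that $\Psi_\nu$ has Lipschitz constant $o(1)$ on the ball of radius $Mh^{3/2}$.

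Choose $M$ large and then $h$ small. The contraction principle gives a solution of (22), continuous in $\nu$, with
$$\|v\|_X+|\varpi|\lesssim h^{3/2}.$$

### 5.3. Removing the scalar

Pair (22) with $e^{-y}g$ over $y\ge-2$, a region that contains the support of $J_hf_*$. By (7),
$$\lambda(\varpi)\big(\mathcal E(f_*)+o(1)\big)=\int_{-2}^\infty e^{-y}(L_\nu g,g)\,dy+\int_{-\infty}^{-2}e^{-y}(N_w(g,g),g)\,dy.$$

Integrate the first term on the right by parts. The boundary term and the terms quadratic in $v$ are $O(h^3)$, and the cross terms are $O(h^{5/2})$. By (20), this integral equals $h(\nu-\nu_0)\mathcal E(f_*)+O(h^2)$.

For $y\le-2$, the part $w-h^2$ of the weight involves only $y',y''\le-1$, where $g=O(h^{3/2})$. Thus $\|N_w(g,g)(y)\|\lesssim h^2e^{2y}$ there, and the second integral is $O(h^{7/2})$.

It follows that $\lambda(\varpi)$ has opposite signs at $\nu=\nu_0\pm h^{1/2}$. So it vanishes at some intermediate $\nu$. For that $\nu$, the function $g$ solves (5), and $g\ne0$ because $\|v\|_X\ll\|g_0\|_X$.

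### 5.4. Proof of (b)

On the support of $\chi_h$, the polynomials $hp^1_{ijk}+p(\varpi)_{ijk}$ are $o(1)$, while $p^0_{ijk}\ge1$. Hence $w\ge h^2$. Fix such a small $h$. From now on we replace $w$ by $h^{-2}w$, which is at least $1$ and equals $1$ on the required set.

Put $U(x)=h^2\nu^{-1/2}u_g(\sqrt\nu\,x)$. Then
$$u_*(t,x)=(1-t)^{-1/2}U(x/\sqrt{1-t})$$
solves (1). Since $|\hat U|\lesssim|\xi|^{-2}(1+|\xi|^2)^{-1}$, the Hausdorff–Young inequality gives $U\in L^q$ for $3<q\le\infty$.

Write $\|u\|_{\mathbb A}=\|\hat u\|_{L^1}$. For $s,r\ge0$, Young's inequality gives
$$\begin{aligned}\||D|^{s+r}e^{t\Delta}Q_w(u,u)\|_{\mathbb A}&\lesssim t^{-(1+r)/2}\|u\|_{\mathbb A}\||D|^su\|_{\mathbb A},\\\|e^{t\Delta}Q_w(u,u)\|_{H^s}&\lesssim t^{-1/2}\|u\|_{\mathbb A}\|u\|_{H^s}.\end{aligned}\tag{23}$$
Iterating the first estimate with $r=\frac12$ in Duhamel's formula for $u_*$ shows that $U$ is smooth. This proves (b). ∎

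## 6. Compactly supported data: proof of (c)

Let $\mathbb A$ be the Banach space of real, divergence-free, $\Gamma$-equivariant fields with $\hat u\in L^1$. By (23) and its bilinear version, (1) is locally well posed in $\mathbb A$, with smooth dependence on the data. Moreover, $H^m$ regularity persists as long as the solution exists in $\mathbb A$.

For $u_0$ near $U$, define
$$\Phi(u_0)=\tfrac12u(\tfrac34,\tfrac\cdot2).$$
Then $\Phi$ is smooth and $\Phi(U)=U$. By scaling, $\Phi^m(u_0)=2^{-m}u(1-4^{-m},2^{-m}\cdot)$ as long as the iterates are defined.

**Step 1: the derivative.** Let $S(t)$ be the linearized flow along $u_*$, so that
$$S(\tfrac34)=e^{\frac34\Delta}+\int_0^{3/4}\mathcal K(t)S(t)\,dt,\qquad\mathcal K(t)=2e^{(3/4-t)\Delta}Q_w(u_*(t),\cdot).$$
Each $\mathcal K(t)$ with $t<\frac34$ is compact. To see this, approximate $\hat u_*(t)$ in $L^1$ by continuous compactly supported functions, and cut off the output frequency near $0$ and $\infty$. This approximates $\mathcal K(t)$ in norm by operators on $L^1$ with continuous compactly supported kernels.

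The map $\mathcal K$ is norm continuous on $[0,\frac34)$, with $\|\mathcal K(t)\|\lesssim(\frac34-t)^{-1/2}$. Approximating it by step functions shows that the integral above is compact. Dilations are isometries of $\mathbb A$. Hence $T=D\Phi(U)$ is the sum of a compact operator and an operator of norm at most $\frac12$.

Outside the closed disc of radius $\frac12$, the spectrum of $T$ therefore consists of isolated eigenvalues of finite multiplicity. Choose $\theta\in(\frac12,1)$ so that the circle of radius $\theta$ avoids the spectrum. Let $\Pi_s,\Pi_u$ be the spectral projections inside and outside this circle. Let $\mathbb A_s,\mathbb A_u$ be their ranges. Then $\dim\mathbb A_u<\infty$.

**Step 2: a stable graph.** Write $\Phi(U+v)=U+Tv+\mathcal Q(v)$. The Lipschitz constant of $\mathcal Q$ tends to zero on shrinking balls. For small $\zeta\in\mathbb A_s$, the Lyapunov–Perron equations
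$$v_m=T^m\zeta+\sum_{0\le l<m}T^{m-1-l}\Pi_s\mathcal Q(v_l)-\sum_{l\ge m}T^{m-1-l}\Pi_u\mathcal Q(v_l)$$
are solved by contraction in the norm $\sup_m\theta^{-m}\|v_m\|$. The solution satisfies $U+v_{m+1}=\Phi(U+v_m)$.

Put $\Xi(\zeta)=\Pi_uv_0$. Then $\Xi(0)=0$, the Lipschitz constant of $\Xi$ tends to zero on shrinking balls, and
$$\Phi^m\big(U+\zeta+\Xi(\zeta)\big)\to U.$$

**Step 3: smooth data on the graph.** The space $\mathcal D=\mathbb A\cap C_c^\infty$ is dense in $\mathbb A$. Indeed, first approximate by fields with $\hat u\in C_c^\infty(\mathbb R^3\setminus\{0\})$. Write each as the curl of a Schwartz potential, cut off the potential, and average the resulting field over $\Gamma$. Consequently there is a linear map $\iota:\mathbb A_u\to\mathcal D$ with $\Pi_u\iota=I$.

For $\varphi\in\mathcal D$ close to $U$, the equation
$$e=-\Pi_u(\varphi-U)+\Xi\big(\Pi_s(\varphi-U+\iota e)\big)$$
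has a solution $e\in\mathbb A_u$ with $\|e\|\lesssim\|\varphi-U\|_{\mathbb A}$, again by contraction. Then $u_0=\varphi+\iota e$ belongs to $\mathcal D$ and lies on the stable graph. Its solution exists on $[0,1)$ and lies in every $H^m$. The convergence $\Phi^m(u_0)\to U$ and continuous dependence on $[0,\frac34]$ give the limit in (c), in $\mathbb A$ and hence uniformly. The blow-up of the norms follows by scaling.

To make the data large, replace $\varphi$ by $\varphi+\delta^{1/2}\psi(\delta\,\cdot)$, where $0\ne\psi\in\mathcal D$ and $\delta\to0$. The added term has norm $O(\delta^{1/2})$ in $\mathbb A$ and norm comparable to $\delta^{-1/2}$ in $\dot B^{-1}_{\infty,\infty}$. The correction $\iota e$ stays bounded in a fixed finite-dimensional subspace of $\mathcal D$. So $\|u_0\|_{\dot B^{-1}_{\infty,\infty}}\to\infty$.

Finally, $u_0$ is axisymmetric without swirl, so its Navier–Stokes solution is global and smooth [La, UY]. ∎

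## 7. Symmetries and small data: proof of (a)

The two cancellations were proved in (2). Invariance under translations, $O(3)$ and scaling is immediate from the symbol.

Decompose the output frequency of $Q_{w-1}$ dyadically. On the support of $w-1$ all three frequencies are comparable, so
$$Q_w(u,v)=-\mathbb P\operatorname{div}\Big(\tfrac12(u\otimes v+v\otimes u)+\sum_{j\in\mathbb Z}T_j(u,v)\Big).$$
Here the symbols of the $T_j$ are dyadic dilates of one smooth compactly supported function, and they are supported where both input frequencies are comparable to $2^j$. Each $T_j$ vanishes when one argument is constant. This gives Galilean invariance.

Let $\Delta_j$ be Littlewood–Paley projections, let $\tilde\Delta_j$ be suitably enlarged ones, and put $k_j(x)=2^{3j}(1+2^j|x|)^{-4}$. Then
$$|T_j(u,v)|\lesssim u_j^\sharp v_j^\sharp,\qquad u_j^\sharp=k_j*|\tilde\Delta_ju|.\tag{24}$$
Define
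$$\|F\|_{\mathcal Y}=\sup_{t>0}t\|F(t)\|_\infty+\sup_{x_0,r}r^{-3}\int_0^{r^2}\!\!\int_{B(x_0,r)}|F|,\qquad\|u\|_{KT}=\big\||u|^2\big\|_{\mathcal Y}^{1/2},$$
and let $\mathcal IF=\int_0^te^{(t-s)\Delta}\mathbb P\operatorname{div}F\,ds$. Koch and Tataru [KT] proved that
$$\|e^{t\Delta}u_0\|_{KT}\lesssim\|u_0\|_{BMO^{-1}},\qquad\|\mathcal IF\|_{KT}\lesssim\|F\|_{\mathcal Y}.$$
We work in the space with the stronger norm
$$\|u\|_*=\|u\|_{KT}+\sup_{j,t}\,2^{-j}(1+4^jt)\|\Delta_ju(t)\|_\infty.$$

Both linear estimates remain true for this norm. The first follows from $BMO^{-1}\subset\dot B^{-1}_{\infty,\infty}$. For the second, the kernel of $\Delta_je^{t\Delta}\mathbb P\operatorname{div}$ is $O(2^je^{-c4^jt}k_j)$. Times $s\le4^{-j}$ contribute $O(2^je^{-c4^jt})\|F\|_{\mathcal Y}$, by the integral part of the $\mathcal Y$ norm on balls of radius $2^{-j}$. If $t>4^{-j}$, later times contribute at most a constant times
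$$2^j\|F\|_{\mathcal Y}\int_{4^{-j}}^te^{-c4^j(t-s)}\frac{ds}s\lesssim\frac{2^j}{1+4^jt}\|F\|_{\mathcal Y}.$$

By (24) and Cauchy–Schwarz, it remains to show that $\|\sum_j(u_j^\sharp)^2\|_{\mathcal Y}\lesssim1$ when $\|u\|_*\le1$. We have $(u_j^\sharp)^2\lesssim4^j(1+4^jt)^{-2}$, and the sum of these bounds is $O(1/t)$. The same bound controls the terms with $2^jr\le1$ in the integral part of the norm.

For $2^jr>1$, split $u$ into its parts inside and outside $B(x_0,2r)$. By Plancherel, the inner part contributes at most a constant times
$$r^{-3}\int_0^{r^2}\!\!\int_{B(x_0,2r)}|u|^2\lesssim1.$$
For the outer part, $k_j*k_j\lesssim k_j$ and Cauchy–Schwarz give, on $B(x_0,r)$,
$$(u_j^\sharp)^2\lesssim4^{-j}r^{-1}\int_{|x-x_0|>2r}|u|^2\,|x-x_0|^{-4}\,dx.$$
Summing over dyadic annuli, the integral of the right side over $0<t<r^2$ is $O(4^{-j}r^{-2})$. The sum of these bounds over $2^jr>1$ is $O(1)$.

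Thus the Duhamel bilinear operator of (1) is bounded for $\|\cdot\|_*$. The contraction principle gives the small-data statement and completes the proof of the theorem. ∎
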